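\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}{\bf Remark}
\newtheorem{example}{\bf Example}

\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\P{\mathbb P}
\def\O{\mathcal O}
\def\cW{\mathcal W}
\def\Sp{\mathrm{Sp}}
\def\SO{\mathrm{SO}}
\def\Tau{\mathrm T}
\def\eps{\varepsilon}
\let\<\langle
\let\>\rangle

\begin{document}

\title[Quadratic multiplication in Calabi--Yau families]
{On quadratic multiplication in one-parameter families of Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In any one-parameter family of Calabi--Yau threefolds with $h^{2,1}=1$ and Zariski dense monodromy in $\Sp_4$, only finitely many fibres carry an algebraic correspondence that generates an imaginary quadratic field acting on $H^3$. The same holds for each real quadratic field, and for all real quadratic fields together unless the Picard--Fuchs equation has an orbifold point of one particular type.
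\end{abstract}

\maketitle

\section{Introduction}

Consider a one-parameter family $X_z$ of Calabi--Yau threefolds with $h^{2,1}=1$. The standard example is the mirror quintic family, whose periods satisfy
\begin{equation}\label{quintic}
\theta^4y-5z(5\theta+1)(5\theta+2)(5\theta+3)(5\theta+4)y=0,\qquad \theta=z\frac{d}{dz}.
\end{equation}
The exterior square of such an equation has order $5$, and ratios of its solutions form a symmetric $2\times2$ matrix $\Tau(z)$. Yang and Zudilin \cite{YZ} studied this matrix as a substitute for the period ratio of an elliptic curve. They found numerically that, at the arguments of two of Guillera's series for $1/\pi^2$, it lies on Humbert surfaces belonging to $\Q(\sqrt5)$ and $\Q(\sqrt{41})$, and they asked for a theory of such points.

For equations of order $2$ and $3$ the corresponding theory is complex multiplication. It supplies infinitely many special values of $z$, and with them infinitely many Ramanujan-type series for $1/\pi$. The analogue for a threefold is an action of a quadratic field on $H^3(X_z,\Q)$. The field may now be imaginary or real, and Guillera's points belong to the real case (see Section~\ref{s7} and \cite{DPVZ}). One would like to know whether there are again infinitely many special values.

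When the monodromy is Zariski dense in $\Sp_4$, the Zilber--Pink conjecture for variations of Hodge structure \cite{Kl}, \cite{BKU} predicts that there are not. The results of \cite{BKU} concern loci of positive dimension and do not reach isolated points. Cadoret and Tamagawa \cite{CT} proved finiteness for special points of bounded degree over $\Q$. The $G$-function method bounds, under suitable hypotheses, the height of a special point in terms of its degree \cite{An}, \cite{Pa}. Neither result bounds the degree, and finiteness is recorded as an open problem in the recent papers \cite{GGKP} and \cite{XW}.

In this article we prove finiteness for all families, without any restriction on the degree. Only finitely many fibres have multiplication by an imaginary quadratic field (Theorem~\ref{t1}). Only finitely many have multiplication by a given real quadratic field, and only finitely many real fields occur if the equation has no ``reflection point'' (Theorem~\ref{t2}). The last condition holds, for instance, for \eqref{quintic}.

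These results fall short of the full conjecture. Our endomorphisms are induced by algebraic cycles, so the statements for Hodge endomorphisms follow only under the Hodge conjecture. We do not treat the rank two attractor points of \cite{Mo} and \cite{COES}, where $H^3$ splits over $\Q$, or the points where $H^3$ is a symmetric cube. Remark~\ref{r-limits} shows where the argument stops.

The proof is $p$-adic, with estimates uniform in $p$. As in the work of Coleman \cite{Co} and Buium \cite{Bu} on torsion points, we bound ramification by studying power series on residue discs, and we locate the remaining points by an obstruction involving Frobenius. Dogra and Pandit \cite{DP} recently applied this plan to unlikely intersections in abelian varieties, and related obstructions go back to Dwork and Ogus \cite{DO}. Inside a disc we apply the Ax--Schanuel theorem to a $p$-adic period map, following Lawrence and Venkatesh \cite{LV}. The idea of comparing a class number with a small split prime comes from Edixhoven \cite{Ed}. What removes all hypotheses on the reduction of the family is that we choose $p$ according to the field: split if the field is imaginary, inert or ramified if it is real.

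Section~\ref{s2} contains the statements and some examples. Section~\ref{s3} describes the Picard--Fuchs equation on a residue disc. Sections~\ref{s4} and~\ref{s5} contain the local estimates, from which the theorems are deduced in Section~\ref{s6}. In Section~\ref{s7} we return to Guillera's series.

\section{Fibres with quadratic multiplication}\label{s2}

It is convenient to work with the equation of order $5$.

\smallskip
\noindent{\bf Assumptions.} Let $S$ be a smooth curve over a number field, and let $(X_s)_{s\in S}$ be a smooth projective family of varieties of dimension $2n$. Let $V$ be an orthogonal direct summand of the local system $H^{2n}(X_s,\Q(n))$, cut out by a relative algebraic correspondence. We assume that $V$ has rank $5$ and Hodge types $(i,-i)$ for $-2\le i\le2$, and that the Zariski closure of its monodromy group contains $\SO_5$. We scale the cup product $\<\ ,\ \>$ so that its determinant on $V$ is a square.
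\smallskip

We say that $s$ has \emph{multiplication by a real quadratic field} $E$ if $V_s$ contains an algebraic class $\gamma$ with $E=\Q(\sqrt{\<\gamma,\gamma\>})$. We say that $s$ has \emph{multiplication by an imaginary quadratic field} $E$ if an algebraic correspondence induces a skew endomorphism $\alpha$ of $V_s$ of rank $2$ whose nonzero eigenvalues generate $E$. In both cases $s$ is an algebraic point, since otherwise $\gamma$ or $\alpha$ would have a finite monodromy orbit.

For a family of Calabi--Yau threefolds with $h^{1,0}=h^{2,0}=0$ and $h^{2,1}=1$, we take the fibre square of the family and let $V_s\subset\bigwedge^2H^3(3)$ be the space of self-adjoint endomorphisms of $H^3$ of trace zero. Then $\gamma^2=\<\gamma,\gamma\>$ for $\gamma\in V_s$. A skew-adjoint endomorphism of $H^3$ whose square is a nonzero scalar acts on $V_s$, by commutator, with rank $2$. So in both cases the definition says that $E$ acts on $H^3$ by algebraic correspondences.

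\begin{Theorem}\label{t1}
Only finitely many points of $S$ have multiplication by an imaginary quadratic field.
\end{Theorem}

To state the second theorem we need the smallest curve over which the differential equation is defined. Let $M$ be the de Rham realization of $V$, with its connection and its Hodge filtration $F$. Twisting by the determinant, we regard its structure group as $G=\SO_5$. Away from the zeros of the Kodaira--Spencer maps, $M$ is a $G$-oper \cite{BD}. It is therefore determined, up to a unique isomorphism, by a projective connection and a quartic differential $q_4$. We have $q_4\ne0$, since otherwise the monodromy would lie in $\mathrm{PGL}_2$. In a coordinate $v$ with $q_4=dv^4$, the projective connection becomes a quadratic differential $q_2$. Put
$$
J_1=q_2^2/q_4,\qquad J_2=q_2/(dJ_1)^2.
$$
Here $J_1$ is not constant, since otherwise the monodromy would be virtually abelian. The rational functions $J_1$ and $J_2$ determine the oper. Hence $M$ descends to the curve $S_0$ with function field $\Q(J_1,J_2)$.

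We call a point of the completion of $S_0$ a \emph{reflection point} if some power of its local monodromy is conjugate to $\operatorname{diag}(1,-1,-1,-1,-1)$.

\begin{Theorem}\label{t2}
\textup{(a)} For each real quadratic field $E$, only finitely many points of $S$ have multiplication by $E$.

\textup{(b)} If there is no reflection point, only finitely many points of $S$ have multiplication by a real quadratic field.
\end{Theorem}

\begin{corollary}
Consider a one-parameter family of Calabi--Yau threefolds as above, with Zariski dense monodromy in $\Sp_4$ and no reflection point. For all but finitely many fibres, either every algebraic correspondence acts on $H^3$ as a scalar, or $H^3$ splits over $\Q$.
\end{corollary}

\begin{proof}
The Hodge numbers are all $1$, so the algebraic endomorphisms of $H^3$ form a product of fields. If $H^3$ does not split, they form a field of degree $1$, $2$ or $4$. In degree $4$ this is a CM field, and it contains a real quadratic field.
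\end{proof}

\begin{example}
Above a reflection point the fourth order equation has no logarithmic solutions. Its exponents $\rho_1<\dots<\rho_4$ satisfy $m(\rho_2-\rho_1)\in\frac12+\Z$ and $m(\rho_3-\rho_2)\in\Z$ for some rational $m$. Thus $(\rho_3-\rho_2)/(\rho_2-\rho_1)$ has even numerator. For \eqref{quintic} this ratio is $1$ at every point without logarithms, so there is no reflection point. The same is true of the non-hypergeometric Hulek--Verrill equation studied in \cite{COES}, all of whose singularities are logarithmic.
\end{example}

\begin{Remark}
Density of the monodromy is necessary, as the symmetric cube of a family of elliptic curves shows. No degenerate fibre is required.
\end{Remark}

\section{The differential equation on a residue disc}\label{s3}

We regard $S$ as a scheme over $\Q$, so that $S(\overline\Q)$ contains all Galois conjugates of each of its points. We are free to remove finitely many points and to pass to a finite cover. We may therefore assume the following.
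\begin{itemize}
\item The family has a semistable model over the completion $\overline S$, and $\det M$ is trivial. We extend $M$ to $\overline S$ with nilpotent residues.
\item The Kodaira--Spencer maps have no zeros on $S$.
\item The map $\pi\colon S\to S_0$ is \'etale and Galois with group $\Sigma$, and $(J_1,J_2)$ separates the points of $S_0$. The group $\Sigma$ acts on $M$.
\end{itemize}

\noindent{\bf Notation.} The letter $C$ denotes constants that depend only on the family and on parameters fixed independently of $p$. The prime $p$ is always larger than such a constant. We fix an embedding $\overline\Q\subset\C_p$, and write $\O$ for the integers of $\C_p$, $W=W(\overline\F_p)$, $K=W[1/p]$, and $\sigma$ for the Frobenius of $K$. Vectors carry the maximum norm.

Cover $\overline S$ by finitely many charts, each with a coordinate and an oriented frame $e_{-2},\dots,e_2$ of $M$. We require that $F^i$ be spanned by the $e_j$ with $j\ge i$, and that $\<e_i,e_j\>$ be $1$ for $i+j=0$ and $0$ otherwise. For $y=\sum y_ie_i\in F^0$, the number $y_0$ does not depend on the frame, and $y_0^2=\<y,y\>$.

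A residue disc $\Delta\subset\overline S(\C_p)$ is \emph{special} if it contains a point of $\overline S\setminus S$. This point is then its centre. In any other disc we may take any $W$-point as the centre. Let $x$ be the coordinate vanishing at the centre, and from now on put $\theta=x\,d/dx$. Horizontal sections satisfy
$$
\theta y=A(x)y,\qquad A_{ij}\in W[[x]],\qquad A_{ij}=0\ \text{ for }j>i+1.
$$
The residue $N=A(0)$ is nilpotent. Each $\kappa_i=A_{i,i+1}$ is a unit times $x^c$, where $c\le C_0$ for a constant $C_0$. In a non-special disc, $N=0$ and $c=1$.

Let $D=D(\Delta)$ be the $K$-space of solutions that are polynomials in $\log x$ with coefficients holomorphic on $\Delta$. We use two standard facts from $p$-adic Hodge theory.

\smallskip
(A) The logarithmic crystalline cohomology of the family is strongly divisible \cite[Theorem~6.2]{Fa}. Thus $D$ has dimension $5$, and its Frobenius is
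$$
\varphi y=\Phi(x)\,\Pi\,y^\sigma(x^p),\qquad \Pi=\operatorname{diag}(p^{-2},\dots,p^2),\qquad \Phi\in G(W[[x]]).
$$

(B) For $z\in\Delta\cap S(\overline\Q_p)$, evaluation at $z$ gives a flag $F_z$ in $D\otimes\C_p$. This makes $D$ the filtered $(\varphi,N)$-module of the $p$-adic realization of $V_z$, restricted to inertia \cite{Fa}, \cite{HK}, \cite{Ts}. Algebraic classes give tensors that are fixed by $\varphi$ and killed by $N$. The module is weakly admissible: for every subobject, the sum of the Hodge weights is at most the sum of the slopes.
\smallskip

The sign $\det\Phi=1$ in (A) holds because $\det V_z\otimes\Q_p$ has a generator of norm $1$.

Call $Q\in\O[G]$ \emph{primitive} if its reduction is a nonzero function on $G_{\overline\F_p}$. Our main examples are Chow forms. For a curve $Y\subset\P^4$, let $Q_Y(h)$ be its Chow form evaluated at the rows $-2$ and $-1$ of $h$. It vanishes exactly when $hY$ meets $\P(F^0)$. In any characteristic other than $2$,
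\begin{equation}\label{codim}
\{h\in G:hv\in F^0\}\quad\text{has codimension $2$ for each $v\ne0$.}
\end{equation}
So $Q_Y$ is not identically zero on $G$. Over $\C_p$ we scale the Chow form so that its largest coefficient is a unit. Its reduction is then the Chow form of a $1$-cycle, and $Q_Y$ is primitive.

For $a\in\Delta$ define a coordinate $t$ by $x=t$ if $a=0$, and by $x=a(1+t)$ if $a\ne0$. Let $H_0(t)t^N$, respectively $H_a(t)$, be the fundamental matrix normalized by $H_a(0)=1$. The recursion for the coefficients, together with $(\operatorname{ad}N)^9=0$, shows that
\begin{equation}\label{coeff}
\text{the coefficient of $t^n$ in $H_a$ has norm at most }|n!|^{-9}\le|p|^{-10n/p}.
\end{equation}
A holomorphic solution satisfies $y=H_a(t)y(a)$.

\begin{Lemma}\label{l1}
Let $Q$ be primitive of bounded degree. Then $Q(H_0(t))$ has a unit coefficient in degree at most $C$. For $a\ne0$, the series $Q(H_a(t))$ has a coefficient of absolute value at least $|a|^C$ in degree at most $C$.
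\end{Lemma}

\begin{proof}
The differential Galois group is $G$. Since $G$ is perfect, this remains true after adjoining $\log x$. So at every complex point of $\overline S$ the series $H_0$ satisfies no polynomial relations beyond those of $G$. Hence the linear map sending $Q$ to the $C$-jet of $Q(H_0)$ is injective for large $C$.

Where $N=0$, the matrix of this map is regular in the centre. By noetherianity one $C$ works at all points, and the map remains injective modulo all large $p$. This proves the first assertion, and the second when $N=0$. If $N\ne0$, the matrix of the jet map at $a$ is regular in $a$ and generically injective. One of its maximal minors is then $a^c$ times a unit on $\Delta$, with $c\le C$.
\end{proof}

\begin{Lemma}\label{l2}
Fix $\eps>0$. For $Q$ as above, $Q(H_0)$ has at most $C$ zeros with $|x|\le|p|^\eps$. If $y\ne0$ is a holomorphic solution, then $y_{-2}$ has at most $C$ zeros in any disc of radius $|p|^\eps$.
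\end{Lemma}

\begin{proof}
Put $r=|p|^{\eps/2}$. Any disc of radius $|p|^\eps$ lies in a disc $|t|\le r$ with $a=0$ or $|a|>r$. On $|t|=r$, the term of degree $n$ in $Q(H_a)$ is at most $r^{n/2}$ by \eqref{coeff}, while some term is at least $r^{2C}$ by Lemma~\ref{l1}. So there are at most $4C$ zeros. For the second assertion, normalize $|y(a)|=1$ and take $Q(h)=(hy(a))_{-2}$.
\end{proof}

\section{Critical points}\label{s4}

Let $k\in\{0,1,2\}$. We call $z\in\Delta$ \emph{$k$-critical} if there is a holomorphic $y\in D$ with
$$
y\ne0,\qquad \varphi y=p^ky,\qquad y(z)\in F^k.
$$
We first bound the ramification of such points.

\begin{Proposition}\label{p1}
If $y\in D$ is holomorphic and nonzero and $\varphi y=p^ky$, then the set $Z(y)=\{z\in\Delta:y(z)\in F^0\}$ has at most $C$ elements. In particular, a critical point has degree at most $C$ over $K$ and satisfies $|z|\le|p|^{1/C}$.
\end{Proposition}

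\begin{proof}
Put $f=y_{-2}$, $\eta=1/(2C_0+4)$ and $\rho=|p|^{\eta/p}$. For $a=0$ or $|a|>\rho$, let $B_a$ be the disc $|t|\le\rho$.

\emph{Step 1: Frobenius centred at $a$.} Put $u(v)=p^{-k}\Pi y^\sigma(v)$ if $a=0$, and $u(v)=p^{-k}\Pi y^\sigma(a^p(1+v))$ otherwise. We claim that
\begin{equation}\label{frob}
y=\Phi_a(t)u(t^p),\qquad \Phi_a\in G(\O[[t]]),\qquad \Phi_a(t)\equiv H_a(t)\Phi(a)\pmod{t^p}.
\end{equation}
For $a=0$ take $\Phi_0=\Phi$. For $a\ne0$ write $(1+t)^p=(1+t^p)e^{p\xi}$ with $\xi\in t\Z_p[[t]]$, define $A_n$ by $\theta^ny=A_ny$ for all solutions $y$, and take
$$
\Phi_a(t)=\Phi(x)\sum_{n\ge0}\frac{(p\xi)^n}{n!}\,\Pi A_n^\sigma\bigl(a^p(1+t^p)\bigr)\Pi^{-1}.
$$
The sum is integral because $(A_n)_{ij}=0$ for $j>i+n$. Taylor's formula gives the first identity in \eqref{frob}. The matrix $\Phi_a\Pi$ carries solutions of the $\sigma$-conjugate equation, evaluated at $v=t^p$, to solutions of the original equation. Comparing fundamental matrices, and taking the terms free of logarithms if $a=0$, gives the congruence.

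\emph{Step 2: each $B_a$ contains at most $C_1$ points of $Z(y)$, for a constant $C_1$.} Let $U(v)$ be the truncation of $u(v)$ in degree $12/\eta$. By \eqref{coeff},
$$
|u(v)-U(v)|\le|p|^2|u(v)|\qquad\text{for }|v|\le|p|^\eta.
$$
The values of $U$ lie on a curve $Y\subset\P^4$ of bounded degree. Put $g(t)=Q_Y(\Phi_a(t))\in\O[[t]]$. At a point of $Z(y)\cap B_a$, the rows $-2$ and $-1$ of $\Phi_a(t)$ annihilate $u(t^p)$. They are therefore congruent modulo $p^2$ to rows that annihilate $U(t^p)$, and so $|g(t)|\le|p|^2$.

By \eqref{frob} and Lemma~\ref{l1}, the maximum of $|g|$ on $B_a$ is at least $\rho^{2C}\ge|p|$, and $g$ has at most $2C$ zeros there. So every point of $Z(y)\cap B_a$ is within $|p|^{1/(2C)}$ of one of these zeros. Now apply Lemma~\ref{l2} to $f$.

\emph{Step 3: if $a\in Z(y)$ and $|a|>\rho$, then $f$ has more than $6C_1$ zeros in $B_a$.} Suppose not. On $|t|\le|p|^{10/p}$ we have $|f|\le|y(a)|$. Jensen's formula then gives $|f|\le|p|^{-60C_1/p}|y(a)|$ on $B_a$. The other coordinates of $y$ are obtained from $f$ by applying $\theta$, taking integral combinations and dividing by the $\kappa_i$. This loses a factor of at most $\rho^{-C}$. So $|y|\le|p|^{-\eta}|y(a)|$ on $B_a$.

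By \eqref{frob} and Cauchy's inequality, $|u'(0)|\le|p|^{-2\eta}|u(0)|$. On the other hand $u'(0)=\Pi A^\sigma(a^p)\Pi^{-1}u(0)$, so that
$$
\bigl|u_i'(0)-p^{-1}\kappa_i^\sigma(a^p)u_{i+1}(0)\bigr|\le|u(0)|\qquad(-2\le i\le1).
$$
Since $|\kappa_i^\sigma(a^p)|\ge|p|^{C_0\eta}$, we get $|u_j(0)|\le|p|^{1/2}|u(0)|$ for all $j\ne-2$. The equation $f(a)=0$ now gives $|\Phi_{-2,-2}(a)|\le|p|^{1/2}$. But $\Phi_{-2,-2}\in W[[x]]$ has a unit coefficient in degree at most $C$, by \eqref{frob} and Lemma~\ref{l1}. Hence $|\Phi_{-2,-2}(a)|\ge\rho^C>|p|^{1/2}$, a contradiction.

\emph{Step 4: $Z(y)\subset B_0$.} Suppose that $a\in Z(y)$ and $r=|a|=|p|^\eps>\rho$. The point $a$ has at least $1/\eps$ conjugates over $K$, and they all lie in $Z(y)$. By Step~2 they occupy at least $1/(C_1\eps)$ disjoint discs $B_{a'}$. By Step~3, $f$ has more than $6/\eps$ zeros on $|x|=r$.

Write $\|\cdot\|_r$ for the Gauss norm on $|x|=r$. The equation $\varphi y=p^ky$ gives
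$$
\|f\|_{r^{1/p}}\le|p|^{-4}\|y\|_r\le|p|^{-4}r^{-4C_0}\|f\|_r\le|p|^{-5}\|f\|_r.
$$
By Jensen's formula, the number $n$ of zeros with $|x|\le r$ satisfies $n\eps(1-1/p)\le5$. This is a contradiction, and Step~2 for $a=0$ completes the proof.
\end{proof}

\begin{Lemma}\label{l3}
Let $z$ be a $k$-critical point of a non-special disc, with solution $y$. If $k\ge1$, then $z\in K$. If $k=0$, then $[K(z):K]\le2$ and $y_0(z)\in K$.
\end{Lemma}

\begin{proof}
Put $f=y_{-2}$. The vector $(f,f',\dots,f^{(4)})$ is obtained from $y$ by a triangular matrix that is invertible over $W[[x]]$. Together with \eqref{coeff}, this shows that $f$ has at most four zeros in $|x|\le|p|^{1/(2C)}$. By Proposition~\ref{p1}, each conjugate of $z$ lies in this disc, and it is a zero of order at least $k+2$. This gives the bounds on the degree.

Suppose that $k=0$ and that $z$ has a conjugate $z'\ne z$. Then $f=(x-z)^2(x-z')^2h$, where $h$ has no zeros in the disc. Hence $f''(z)/f''(z')$, and with it $y_0(z)/y_0(z')$, is congruent to $1$ modulo the maximal ideal. Both $y_0(z)$ and $y_0(z')$ have square $\<y,y\>$, so they are equal.
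\end{proof}

\begin{Proposition}\label{p2}
At most $Cp$ residue discs contain a $k$-critical point.
\end{Proposition}

\begin{proof}
Work modulo $p$. Let $\kappa$ be the Frobenius pullback of the Kodaira--Spencer endomorphism of $\operatorname{gr}M$, taken along a local generator of the logarithmic tangent bundle. The matrix $\Phi$ is defined on each chart once a lift of Frobenius is chosen. Let $R_k(\Phi,\kappa)$ be the resultant of
$$
\bigl(\Phi\exp(s\kappa)e_k\bigr)_{-2}\qquad\text{and}\qquad\bigl(\Phi\exp(s\kappa)e_k\bigr)_{-1},
$$
regarded as polynomials in $s$ of formal degree $k+2$.

By Taylor's formula, a change of the lift replaces $\Phi$ by $\Phi\exp(\xi\kappa)$ for some function $\xi$. This does not change the resultant. A change of frame multiplies $\Phi$ on the left by a triangular matrix, and on the right by the Frobenius pullback of a diagonal matrix. So $R_k$ is a section of $L_1\otimes L_2^{\otimes p}$ on $\overline S_{\overline\F_p}$, for line bundles $L_1$ and $L_2$ independent of $p$.

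At the centre of a non-special disc, \eqref{frob} shows that $R_k\equiv Q_Y(H_0(x))\pmod{x^p}$, up to a nonzero constant. Here $Y$ is the curve $s\mapsto\Phi(0)\exp(s\kappa(0))e_k$. By Lemma~\ref{l1}, the section $R_k$ does not vanish identically on any component. So it has at most $Cp$ zeros.

It remains to show that $R_k$ vanishes at every non-special disc containing a $k$-critical point $z$. If $z\in K$, take $z$ as the centre and normalize $|y(0)|=1$. Then
$$
y(0)=\Phi(0)p^{-k}\Pi y(0)^\sigma\equiv y_k(0)^\sigma\,\Phi(0)e_k\pmod p.
$$
So $\Phi(0)e_k\in F^0$ modulo $p$, and $s=0$ is a common root.

Otherwise $k=0$, and $y_{-2}$ has four zeros of absolute value at most $|p|^{1/2}$. With $|y(0)|=1$, this forces $y_{-2}(0),y_{-1}(0)\in p^2W$ and $y_0(0),y_1(0)\in pW$. Hence, modulo $p$, the vector $y(0)$ is a nonzero multiple of both $e_2$ and $\Phi(0)e_{-2}$. So $s=\infty$ is a common root.
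\end{proof}

\begin{Lemma}\label{l4}
If $k\ge1$ or $N\ne0$, then $\Delta$ contains at most $C$ points that are $k$-critical.
\end{Lemma}

\begin{proof}
Let $D_k$ be the span of the holomorphic solutions with $\varphi y=p^ky$. We claim that $\dim D_k\le2$. For $k\ge1$ this holds because $D_k$ is isotropic. If $N\ne0$, then $D_0\subset\ker N$ and $\dim\ker N\le3$. The slope zero part of $D$ is nondegenerate of odd dimension, and it is not all of $D$ because $N$ lowers slopes. If $\dim D_0=3$, this part would equal $\ker N$. That is impossible, since $\ker N$ has the nonzero radical $\ker N\cap\operatorname{im}N$.

So the vectors $y(0)$ with $y\in D_k$ lie on a line $Y\subset\P^4$, and every $k$-critical point is a zero of $Q_Y(H_0)$. Apply Proposition~\ref{p1} and Lemma~\ref{l2}.
\end{proof}

\section{Non-split points}\label{s5}

We turn to the remaining case, $k=0$ and $N=0$. Let $z\in\Delta\cap S(\overline\Q_p)$ be $0$-critical with solution $\gamma$, and put $\lambda=\gamma_0(z)$. By weak admissibility, $\gamma$ is unique up to $\Q_p^\times$ and $\lambda\ne0$. Also $\lambda^2=\<\gamma,\gamma\>\in\Q_p$. We call $z$ \emph{non-split} if $\lambda\notin\Q_p$.

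\begin{Proposition}\label{p3}
Let $\Delta$ be a disc with $N=0$. If its centre lies above a reflection point, disregard the points for which $\Q_p(\lambda)$ is ramified. Then $\Delta$ contains finitely many non-split points, and at most $C$ of them if $\Delta$ is special.
\end{Proposition}

We shall realize these points as isolated points of analytic sets. The next lemma counts such points uniformly in $p$.

\begin{Lemma}\label{l5}
Fix $\eps>0$ and $c_1,\dots,c_r\in\overline S(\overline\Q)$ with $N=0$. Let $H^{(i)}(x_i)$ be the normalized fundamental matrix at $c_i$. For a tuple $h=(h_1,\dots,h_r)$ of $5\times l$ matrices with $l\le5$, put
$$
Z_h=\{(x_1,\dots,x_r):\text{for some }v\ne0,\ H^{(i)}(x_i)h_iv\in F^0\text{ for all }i\}.
$$
For every $h$ over $\C_p$, the set $Z_h$ has at most $C$ isolated points with all $|x_i|\le|p|^\eps$.
\end{Lemma}

\begin{proof}
The set $Z_h$ is defined by an ideal $\mathfrak a$ of minors. By the differential equation, the Taylor coefficients of these minors at $x$ are regular functions of $x$, $H(x)=(H^{(i)}(x_i))_i$ and $h$. A point $x\in Z_h$ is isolated exactly when $\mathfrak a+\mathfrak m_x^{n+1}$ has colength at most $n$ for some $n$. This is a Zariski open condition on $(x,H(x),h)$.

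Now consider the condition that $x^{(1)},\dots,x^{(m)}$ be distinct isolated points of $Z_h$ for some $h$. By Chevalley's theorem it is a finite union of systems
\begin{equation}\label{system}
P_1=\dots=P_b=0,\qquad P_0\ne0,
\end{equation}
where the $P_j$ are regular functions of the $x^{(a)}$ and $H(x^{(a)})$, defined over a number field $L$. Over $\C$, the parts of the sets $Z_h$ in a small polydisc form a globally subanalytic family. So their numbers of isolated points are bounded \cite{vdD}, and for some $m$ no system \eqref{system} has a complex solution near the origin. Fix this $m$ and one of the systems. By the analytic Nullstellensatz, some power $P_0^e$ lies in the ideal $I=(P_1,\dots,P_b)$ of the formal power series ring over $L$.

We transfer this relation to $\C_p$. Choose combinations $G_j$ of $P_1,\dots,P_b$, with polynomial coefficients, whose forms of lowest degree generate the initial ideal of $I$. For large $p$ these forms have norm $1$, and the quotient of the ring of $p$-integral polynomials by them is torsion free. So each form in the initial ideal is a combination of them with coefficients of no larger norm.

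At radius $|p|^{\eps/2}$, the series $P_0^e$ has finite Gauss norm and each $G_j$ has the same Gauss norm as its initial form, by \eqref{coeff}. Cancelling the initial form of $P_0^e$, then that of the remainder, and so on, never increases the norm. We obtain $P_0^e=\sum a_jG_j$, with series $a_j$ whose terms are bounded at this radius. They converge on the polydisc of radius $|p|^\eps$, so \eqref{system} has no solution there.
\end{proof}

We also need a consequence of the Ax--Schanuel theorem. Let $\mathcal F$ be the flag variety of $G$, which has dimension $4$.

\begin{Lemma}\label{l6}
Let $(x_1(s),\dots,x_r(s))$ be a germ of an analytic curve in $S(\C)^r$. Suppose that no $x_i$ is constant and that the points $\pi(x_i(0))$ are distinct. Then any algebraic subset of $\mathcal F^r$ containing the image of the germ under the period map has dimension at least $3r+1$.
\end{Lemma}

\begin{proof}
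The connected algebraic monodromy group over the Zariski closure of the germ maps onto each factor of $G^r$. Suppose that it is a proper subgroup. By Goursat's lemma, two of the pullbacks of the local system become isomorphic over a finite cover. An irreducible local system carries at most one Hodge filtration, up to a shift \cite[Proposition~1.13]{De}. So the two opers are isomorphic, and $\pi(x_i)=\pi(x_j)$, contrary to assumption.

Hence the germ lies in no proper weakly special subvariety. By the theorem of Bakker and Tsimerman \cite[Theorem~1.1]{BT}, the Zariski closure of its graph in $S^r\times\mathcal F^r$ then has dimension at least $\dim\mathcal F^r+1=4r+1$.
\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{p3}}]
Let $z$ be a non-split point.

\emph{Step 1: conjugate flags.} Since $\overline S$ is defined over $\Q_p$, the map $\varphi$ is the composite of conjugation $\sigma\colon D(\Delta)\to D(\sigma\Delta)$ and a linear isometry $\Psi\colon D(\sigma\Delta)\to D(\Delta)$. The Frobenius structure commutes with $\Sigma$. Indeed, it differs from its transform by $\tau\in\Sigma$ by a horizontal $G$-automorphism of $M$ on $\overline S$. Such an automorphism is algebraic by GAGA, and hence trivial.

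Let $\cW$ be the Weil group of $\Q_p$. An element $w$ of degree $j$ acts on $D\otimes\C_p$ by $\varphi^j\otimes w$. This action fixes $\gamma$, and $wF_z=\Psi^jF_{wz}$. Put $\chi(w)=w(\lambda)/\lambda$, a nontrivial quadratic character. The planes $wF_z^1$ are isotropic in $\gamma^\perp$, and the sign of $\lambda$ distinguishes the two rulings of this quadratic space. Therefore
\begin{equation}\label{ruling}
\dim(F_z^1\cap wF_z^1)=1\qquad\text{if }\chi(w)=-1.
\end{equation}

Let $\cW_0$ be the stabilizer of $\pi(z)$, and let $d$ be its index. For $w\in\cW_0$ of degree $j$ we have $wz=\tau z$ with $\tau\in\Sigma$. Put $g_w=\Psi^j\tau\in\SO(D)$. It commutes with $\varphi$, and $wF_z=g_wF_z$. The uniqueness of $\gamma$ gives $g_w\gamma=\pm\gamma$, and comparing the values of $\lambda$ gives $g_w\gamma=\chi(w)\gamma$.

\emph{Step 2: an analytic set attached to $z$.} If $d\le3$, choose representatives $w_1=1,\dots,w_d$ of $\cW/\cW_0$ with degrees in $[0,2]$. Let $T$ be the $K$-span of
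$$
\{y\in D:\varphi y=y,\ g_wy=\chi(w)y\text{ for all }w\in\cW_0\}.
$$

If $d\ge4$, put $T=D$. Choose $w_1=1,w_2,w_3,w_4$ in distinct cosets, with degrees in $[0,5]$, so that $\chi$ takes each value twice. To see that this is possible, let $\nu$ be the least positive degree in $\cW_0$. If $\nu\ge4$, use the degrees $0,1,2,3$, adjusting by inertia when $\chi$ is ramified. If $\nu\le3$, each coset has a representative with degree in $[0,2]$. Then either half of the cosets have each sign, or we can change signs by an element of $\cW_0$ of degree $\nu$.

Let $j_i$ be the degree of $w_i$, and put
$$
Z=\Bigl\{(x_i)\in\prod_i\sigma^{j_i}\Delta:\ (T\otimes\C_p)\cap\bigcap_i\Psi^{j_i}F^0_{x_i}\ne0\Bigr\}.
$$
It contains the point $(w_iz)$, whose coordinates are at most $|p|^{1/C}$ by Proposition~\ref{p1}. At most $C$ sets $Z$ arise as $z$ varies in $\Delta$, because for $d\le3$ the space $T$ is determined by a set of maps $\pm\Psi^\nu\tau$ with $\nu\le3$.

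It now suffices to show that $(w_iz)$ is isolated in $Z$. Indeed, an analytic subset of a closed polydisc has finitely many isolated points. For special discs the centres belong to the fixed finite set $\overline S\setminus S$, so Lemma~\ref{l5} applies.

\emph{Step 3: if the point is not isolated, then $d\le3$ and $\dim T\ge d+2$.} The formal germ of $Z$ at the point is defined by formal solutions of the Picard--Fuchs equation. Transport it by an isomorphism $\C_p\cong\C$. We obtain a complex analytic germ of positive dimension, and in it a curve $(x_i(s))$.

Suppose that $r\ge1$ of the coordinates are nonconstant. Let $T_1$ be the intersection of $T\otimes\C_p$ with the spaces $w_iF^0_z$ belonging to the constant coordinates. By \eqref{codim}, the $r$ moving flags lie in an algebraic set of dimension at most $\dim T_1-1+2r$. Lemma~\ref{l6} gives
$$
\dim T_1\ge r+2.
$$
If all coordinates move, this is the assertion. Otherwise $\dim T_1=3$ and $r=1$, and $w_iF_z^0=T_1$ for every constant coordinate. For $d\ge4$ there are three constant coordinates, both signs occur among them, and this contradicts \eqref{ruling}.

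For $d\le3$, the $\cW$-stable space $T\otimes\C_p$ then contains every $wF_z^0$. By \eqref{ruling} it contains $\ell^\perp$ for an isotropic line $\ell$. An isometry that fixes $\ell^\perp$ pointwise is trivial, so $\chi(w)g_w=1$ on $\cW_0$. The slope zero part of $D$ has odd dimension and contains $T$, so it is all of $D$. Thus $T=D$, and again $\dim T\ge d+2$.

\emph{Step 4: the inequality $\dim T\ge d+2$ forces a reflection point.} Suppose first that $T=D$. Since $\det g_w=1$, both $g_w$ and $\chi$ are trivial on $\cW_0$. So $d=2$, and the orbit of $F_z$ consists of two flags. The line in \eqref{ruling} is then $\cW$-stable. It is a subobject of slope zero contained in $F_z^1$, which contradicts weak admissibility.

We are left with $d=1$, $\dim T\in\{3,4\}$, and with $d=2$, $\dim T=4$. Let $w\in\cW_0$. The isometry $\chi(w)g_w$ fixes $T$ pointwise and has determinant $\chi(w)$. Recall that an isometry $g$ has determinant $(-1)^{\operatorname{rank}(g-1)}$. So $\chi(w)g_w$ is a reflection if $\chi(w)=-1$. If $d=2$ and $\chi(w)=1$, it is trivial.

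Suppose that $\cW_0$ has an element of degree $1$. Then it has one, say $w$, for which the fixed space $T'$ of $\chi(w)g_w$ has dimension at least $4$. (For $d=1$, take $w$ with $\chi(w)=-1$.) Write $g_w=\Psi\tau$, so that $\varphi=g_w\tau^{-1}\sigma$. The semilinear map $\tau^{-1}\sigma$ preserves the natural lattice in $D$. Hence the $\varphi$-stable space $T'$ has slope zero. By successive approximation, $\tau^{-1}\sigma$ has infinitely many fixed points in $\Delta(K)$, all algebraic over $\Q_p$. Choose one, $a$, that lies in $S$. Then $\varphi F_a=g_wF_a$. So $T'\cap F_a^1$ is a nonzero $\varphi$-stable space of slope zero, which contradicts weak admissibility at $a$.

Therefore $d=2$ and $\cW_0$ is the Weil group of $\Q_{p^2}$. As $\dim T=4$, all slopes of $D$ are zero. As $T\ne D$, the character $\chi$ is nontrivial on $\cW_0$. So $\Q_p(\lambda)$ is ramified, and some inertia element $w$ has $\chi(w)=-1$. Then $g_w$ is induced by an element of $\Sigma$ that preserves $\Delta$ and acts on $D$ as minus a reflection. Thus $\Delta$ is special and its centre lies above a reflection point. These are the points we disregarded.
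\end{proof}

\section{Proof of the finiteness theorems}\label{s6}

Suppose that $s$ has multiplication by an imaginary quadratic field $E$, given by $\alpha$ with nonzero eigenvalues $\pm\mu$. Since $\alpha$ is skew and preserves the Hodge decomposition, the corresponding eigenlines have Hodge weights $\pm k$ with $k\in\{1,2\}$. Write $-d_E$ for the discriminant of $E$, $h_E$ for its class number, and $\omega(d_E)$ for the number of prime factors of $d_E$.

\begin{Lemma}\label{l7}
We have $12\,[\Q(s):\Q]\ge4^{-\omega(d_E)}h_E$.
\end{Lemma}

\begin{proof}
The algebraic skew endomorphisms of $V_s$ form a $\Q$-space of dimension at most $2$. The Galois group acts on it through a finite group, of order at most $12$. So $\alpha$ is induced by a cycle over a field $L\supset E$ with $[L:\Q(s)]\le24$.

Let $\mathfrak Q$ be a prime of $L$ of degree one above a large prime $q$, and let $\mathfrak q$ be the prime of $E$ below it. Let $\psi$ be the trace of the Frobenius at $\mathfrak Q$ composed with the projector $(\alpha^2+\mu\alpha)/2\mu^2$. By the Lefschetz formula, $\psi$ lies in $E$ and is the same in $\ell$-adic and crystalline cohomology. It is the eigenvalue of Frobenius on an eigenline of $\alpha$. So it is a unit outside $q$, and $\psi\overline\psi=1$. By weak admissibility its valuation at $\mathfrak q$ is $\pm k$.

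Hence $(\psi)=(\mathfrak q/\overline{\mathfrak q})^{\pm k}$, and $\mathfrak q^4$ is principal. The classes of these primes $\mathfrak q$ generate the image of the norm map from the class group of $L$. By class field theory this image has index at most $[L:E]$. By genus theory, at most $4^{\omega(d_E)}$ classes have order dividing $4$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{t1}}]
Let $p$ be a large prime that splits in $E$, and let $s$ have multiplication by $E$. By (B), the eigenline of $\alpha$ of weight $k$ is a direct summand of the filtered $(\varphi,N)$-module at $s$. So it has slope $k$ and is killed by $N$, and $s$ is $k$-critical. By Proposition~\ref{p2} and Lemma~\ref{l4}, at most $Cp$ points have multiplication by $E$. Here $C$ does not depend on $E$.

It remains to bound $d_E$. Pollack \cite[Theorem~1.3]{Po} proved that, for any $\eps>0$ and all large $d_E$, at least $\log d_E$ primes up to $d_E^{1/4+\eps}$ split in $E$. So for large $d_E$ we may take $p\le d_E^{1/3}$. All conjugates of $s$ have multiplication by $E$, and Lemma~\ref{l7} gives
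$$
4^{-\omega(d_E)}h_E\le Cd_E^{1/3}.
$$
By Siegel's theorem the left side exceeds $d_E^{2/5}$ for large $d_E$. Hence $d_E$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{t2}}]
By (B), a point with multiplication by a real quadratic field $E$ is $0$-critical, with $\lambda=\pm\sqrt{\<\gamma,\gamma\>}$. For (a), choose a large prime $p$ that is inert in $E$. Then all these points are non-split, and $\Q_p(\lambda)$ is unramified. They lie in finitely many discs by Proposition~\ref{p2}. Each disc contains finitely many of them, by Lemma~\ref{l4} and Proposition~\ref{p3}.

For (b), note that all but finitely many quadratic fields are ramified at some large prime $p$. By (a) we need only consider these fields. Then $\lambda\notin K$, so by Lemma~\ref{l3} every point with multiplication by $E$ lies in a special disc. By Lemma~\ref{l4} and Proposition~\ref{p3} there are at most $C$ such points. In particular, each has degree at most $C$ over $\Q$, with $C$ independent of $E$.

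We conclude with the theorem of Cadoret and Tamagawa \cite[Theorem~1.1]{CT}. If the geometric monodromy of an $\ell$-adic local system on a curve over a number field has perfect Lie algebra, then the Galois image is open in the generic image at all but finitely many points of bounded degree. At our points the Galois image is not open, since $\gamma$ has a finite orbit.
\end{proof}

\begin{Remark}\label{r-limits}
Proposition~\ref{p3} is false without the word ``non-split''. If the Frobenius over $\F_{p^2}$ acts trivially on $D$, then $F_z^0\cap\varphi F_z^0$ is nonzero and $\varphi$-stable for every $\Q_{p^2}$-point $z$ of the disc. All these points are $0$-critical. We cannot show that a general family has a prime without such discs, and this is why rank two attractor points escape the argument. The obstacle at a reflection point is narrower. By Step~4 in the proof of Proposition~\ref{p3}, it arises only if all slopes at that point vanish. So Theorem~\ref{t2}(b) remains true whenever this happens for only finitely many $p$.
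\end{Remark}

\section{Guillera's formulas and Humbert surfaces}\label{s7}

The two series for $1/\pi^2$ from \cite{Gu} that are examined in \cite{YZ} belong to the equation
\begin{equation}\label{5F4}
\theta^5y-32z(2\theta+1)^5y=0,\qquad\theta=z\frac d{dz},
\end{equation}
at $z=-2^{-12}$ and $z=-2^{-20}$. Write $\Tau=\left(\begin{smallmatrix}\tau_1&\tau_2\\\tau_2&\tau_3\end{smallmatrix}\right)$ as in \cite{YZ}, and let a prime denote $d/d\tau_1$, so that $\tau_3'=(\tau_2')^2$. The relations observed there can be put in the form
$$
P:=(\tau_2+b)^2-(\tau_1-2)(\tau_3-c)=n,\qquad(\tau_1-2)\tau_2'-\tau_2-b=\sqrt n,
$$
with $(b,c,n)=(1,\frac32,5)$ and $(3,\frac72,41)$. We have identically
$$
P-(\tau_1-2)P'=\bigl((\tau_1-2)\tau_2'-\tau_2-b\bigr)^2.
$$
So the two relations say that the curve $\Tau(z)$ is \emph{tangent} to the Humbert surface $P=n$. Equivalently, a rational vector $\gamma$ is orthogonal to $F^2$ and to its derivative, that is, $\gamma$ is a Hodge class. Its norm is $n$ up to a square.

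The monodromy of \eqref{5F4} is Zariski dense in $\mathrm O_5$ by \cite{BH}. Under the Hodge conjecture, Theorem~\ref{t2}(a) therefore shows that each real quadratic field accounts for only finitely many tangencies, although it has infinitely many Humbert surfaces. The singularity $z=1/1024$ is a reflection point, so part (b) does not apply to \eqref{5F4}. It does apply to \eqref{quintic}. Under the same conjecture, the period curve of the mirror quintic has only finitely many points of tangency with all Humbert surfaces of non-square discriminant together.

\end{document}
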